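# A note on invariant convex sets in Minkowski space.

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $S$ be a closed, oriented surface of genus at least $2$. An affine deformation of a Fuchsian representation of $\pi_1(S)$ preserves many future-complete and past-complete convex subsets of $\mathbb R^{2,1}$. The boundary of such a set need be neither smooth nor spacelike, but it always has a marked length spectrum. We show that, light cones aside, a pair consisting of one set of each kind is determined, together with the affine deformation, by its two spectra. The pairs of spectra which occur are exactly the filling pairs of limits of negatively curved spectra, and the correspondence is a homeomorphism.

This unites the parametrisations of flat spacetimes by pairs of metrics and by pairs of measured laminations, and covers all the intermediate degenerate data. It also shows that the length spectrum compactification of the space of negatively curved metrics on $S$ is a Hilbert cube.

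**Classification AMS:** 30F60, 53C45, 53C50

## 1 - Overview.

Fix a closed, oriented surface $S$ of genus at least $2$. The Weyl problem asks whether two given metrics on $S$ are induced on a pair of convex surfaces in exactly one $3$-manifold of given constant curvature. For smooth metrics and quasi-Fuchsian hyperbolic manifolds, existence is due to Labourie [19] and uniqueness to Schlenker [24]. In the anti de Sitter case, existence is due to Tamburelli [27], and uniqueness was recently obtained by Prosanov, Schlenker & Smith [22].

In the flat case, one looks for an affine deformation of a Fuchsian group, together with two invariant convex surfaces in Minkowski space. In [17], Fillastre & Smith proved existence and uniqueness for metrics of constant negative curvature, using a functional of Bonsante, Mondello & Schlenker [8]. Smith [25] extended this to variable negative curvature. Fillastre & Prosanov [15] treated polyhedral metrics, and suggested CAT(0) metrics as a common generalisation. For these, Fillastre & Slutskiy [16] had constructed Fuchsian embeddings, without uniqueness. In parallel, it is known from the work of Bonahon [6] (c.f. also [9]) that non-trivial affine deformations are parametrised by filling pairs of measured laminations. These are dual to the real trees onto which the boundaries of the two maximal invariant convex sets collapse.

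In this paper, we solve the problem for *all* invariant convex sets. Our main concern is with those which meet the boundary of the spacetime. Their induced metrics degenerate, and may be $2$-dimensional in some places and tree-like in others. We therefore record them by their marked length spectra. We show that a single filling condition is necessary and sufficient for existence, that the solution is unique, and that it depends continuously on the data.

The proof has two parts. The first, in Section 4, recovers the degenerate metric from its spectrum. It adapts the averaging argument of Otal [21] (c.f. also [12], [1] and [10]) to degenerating sequences. The second, in Section 5, recovers the convex sets and the holonomy from the metrics. It rests on the observation that the functional of [8] and [28] is convex under Minkowski addition. The resulting inequality survives arbitrary degeneration, and replaces the Weil-Petersson convexity used in [17], [25] and [15].

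## 2 - Definitions and statement of result.

Write $\Gamma:=\pi_1(S)$, and let $\mathrm T[S]$ denote Teichmüller space. Let $\mathbb H^2$ be the future unit hyperboloid in $\mathbb R^{2,1}$, where $\langle x,y\rangle=x_1y_1+x_2y_2-x_3y_3$. An *affine deformation* is a homomorphism $(\rho,\tau)$ from $\Gamma$ into $G:=\mathrm{SO}_0(2,1)\ltimes\mathbb R^{2,1}$ whose linear part $\rho$ is the holonomy of some $h\in\mathrm T[S]$.

A *future convex set* of $(\rho,\tau)$ is a non-empty, closed, convex, invariant, proper subset $K\subset\mathbb R^{2,1}$ which contains the future of each of its points. We say that $K$ lies *over* $h$. *Past convex sets* are defined likewise. By [20], there is a largest set of each kind. We call these the *Mess domains*. The quotients of their interiors are the two components of the GHMC Minkowski spacetime with holonomy $(\rho,\tau)$.

The boundary of a future convex set $K$ is the graph of a convex, $1$-Lipschitz function $u_K:\mathbb R^2\to\mathbb R$. Each Lipschitz curve $c$ in $\partial K$ thus has a length $\int\langle\dot c,\dot c\rangle^{1/2}$, and the infimum of lengths defines a pseudo-distance $d_K$. Let $Y_K$ be the completion of the associated metric space. The *spectrum* of $K$ is the function on $\Gamma$ given by
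$$\ell_K(\gamma):=\inf_{p\in\partial K}d_K(p,\gamma p).$$
The same definitions apply to past convex sets.

Let $\mathcal L[S]\subset\mathbb R^\Gamma$ be the closure, under pointwise convergence, of the set of marked length spectra $\ell_g$ of smooth, negatively curved metrics $g$ on $S$. We say that a pair $(\ell_+,\ell_-)\in\mathcal L[S]^2$ *fills* whenever $\ell_++\ell_-\geq c\,\ell_h$ for some $c>0$ and some hyperbolic metric $h$.

Let $\mathcal K_1[S]$ be the space of triples $(\rho,\tau,K)$, where $K$ is a future convex set of $(\rho,\tau)$. Let $\mathcal K_2[S]$ be the space of quadruples $(\rho,\tau,K_+,K_-)$, where $K_+$ and $K_-$ are a future and a past convex set of $(\rho,\tau)$, other than the two solid light cones of a point. Both spaces are taken modulo $G$. They are topologised by pointwise convergence of the homomorphisms and locally uniform convergence of the graphs. We prove

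**Theorem 2.1**

*The map $\Phi(\rho,\tau,K_+,K_-):=(\ell_{K_+},\ell_{K_-})$ is a homeomorphism from $\mathcal K_2[S]$ onto the set of filling pairs in $\mathcal L[S]\times\mathcal L[S]$.*

We also prove the following one-sided version, in which no filling condition appears.

**Theorem 2.2**

*The map $(\rho,\tau,K)\mapsto(h,\ell_K)$ is a homeomorphism from $\mathcal K_1[S]$ onto $\mathrm T[S]\times\mathcal L[S]$.*

**Remark 2.1.** By Proposition 4.1, prescribing $\ell_K$ is the same as prescribing $Y_K$ up to equivariant isometry. Theorem 2.1 thus contains the existence and uniqueness statements of [17], [25] and [15] for pairs of metrics, with uniqueness now holding among all convex sets. It does not address the real-analyticity established in [17].

The set $\mathcal L[S]$ contains the spectra of all locally CAT(0) metrics and the intersection functions of all measured laminations, as we verify in Section 5. Being closed, it also contains the mixed structures of Duchin, Leininger & Rafi [14], which are flat on a subsurface and laminar on its complement. Any two such data which fill may be prescribed. For example,

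**Corollary 2.3**

*Let $d$ be a locally CAT(0) metric and let $\lambda$ be a measured lamination on $S$. There exists a unique marked GHMC Minkowski spacetime whose future component contains a convex Cauchy surface with induced metric $d$, and whose past component has Mess lamination $\lambda$. This surface is also unique.*

Theorem 2.2 also determines the topology of the space of data.

**Corollary 2.4**

*The space $(\mathcal L[S]\setminus\{0\})/\mathbb R_{>0}$ is homeomorphic to the Hilbert cube.*

## 3 - Convex sets.

In this section and the next, all convex sets are future convex sets. The *support function* of $K$ is $H(x):=\sup_{p\in K}\langle p,x\rangle$. The set where it is finite is a non-zero, $\rho$-invariant, convex subcone of the closed future cone, and so contains $\mathbb H^2$. Furthermore,
$$H(\rho(\gamma)x)=H(x)+\langle\tau(\gamma),\rho(\gamma)x\rangle.\tag{1}$$
The restriction of $H$ to the unit disk in $\{x_3=1\}$ is the Legendre transform of $u_K$. Thus $H$ determines $K$, and $K_n\to K$ if and only if $H_n\to H$ locally uniformly on $\mathbb H^2$ (Theorems 7.17 and 11.34 of [23]). In that case, for any $C$ and any bounded sequence $(x_n)$ in $\mathbb H^2$, the *caps* $\{p\in K_n: -\langle p,x_n\rangle\leq C\}$ are uniformly bounded. Define
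$$B:=\mathrm{Hess}_h(H)-H\,\mathrm{Id},\qquad m(K):=\int_S\mathrm{Tr}(B)\,\mathrm{dArea}_h.$$
Here $B$ is a non-negative, symmetric, matrix-valued measure on $S$. It satisfies $d^\nabla B=0$ in the sense of distributions, and determines $K$ up to translation.

A *Codazzi field* of a metric $g$ is a smooth, symmetric section $A$ of $\mathrm{End}(TS)$ with $d^\nabla A=0$. When $A$ is positive, the Levi-Civita connection of $g(A\cdot,A\cdot)$ is $A^{-1}\nabla A$.

We call $K$ *regular* whenever $B$ is smooth and positive definite. The inverse Gauss map $X(x):=\nabla H(x)-H(x)x$ then parametrises $\partial K$, and $dX=B$. The induced metric is $g_B:=h(B\cdot,B\cdot)$, which has curvature $-1/\mathrm{Det}(B)$. Every positive Codazzi field of $h$ arises in this way, by integration. We will use the following known results.

**Theorem 3.1, Bonsante & Fillastre [7], Trapani & Valli [28], Smith [25]**

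*(1) Every convex set is a limit of regular convex sets of the same affine deformation, the support functions converging uniformly (Appendix of [7]).*

*(2) For any two smooth, negatively curved metrics $g$ and $g'$ on $S$, there is a positive Codazzi field $A$ of $g$ such that $g(A\cdot,A\cdot)$ is isotopic to $g'$ ([28], c.f. Section 1.3 of [25]).*

*(3) Any two such metrics are induced on the boundaries of a future and a past convex set of some affine deformation (Theorem 1.1.1 of [25]).*

After subtracting small constants from the support functions and extracting a subsequence, we may take the sequence in (1) to be increasing. We then call it an *exhaustion* of $K$. Throughout, we identify all boundaries with $\mathbb R^2$ by vertical projection, and we write $d_n:=d_{K_n}$.

**Lemma 3.2**

*The function $m$ is continuous. If $(\rho_n)$ converges to a Fuchsian representation and $m(K_n)$ is bounded, then, after translations, $(\rho_n,\tau_n,K_n)$ has a convergent subsequence.*

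**Proof:** Let $\chi$ be a smooth function of compact support whose $\rho(\Gamma)$-translates sum to $1$. It may be chosen to vary continuously with $\rho$. Since $m(K)=\int_{\mathbb H^2}H\,(\Delta-2)\chi$, continuity follows.

Now translate so that $H_n\geq0$ and $H_n(0,0,1)=0$. On the unit disk, the Euclidean Hessian of $H_n$ is a fixed positive function times $h(B_n\cdot,\cdot)$, and so has locally bounded mass. For a convex function vanishing at the origin, the mean over a centred circle is at most $1/2\pi$ times the mass of the Laplacian inside that circle. The $H_n$ are therefore locally uniformly bounded, and a subsequence converges. By $(1)$, so do the cocycles. $\square$

**Lemma 3.3**

*(1) If $K_n\to K$ and the $K_n$ are regular, then $d_n\to d_K$ locally uniformly, and geodesic segments of $\partial K_n$ with bounded ends remain bounded.*

*(2) The map $K\mapsto\ell_K$ is continuous and takes values in $\mathcal L[S]$.*

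*(3) If $K$ is regular and $c$ is the closed, unit speed $h$-geodesic representing $\gamma$, then*
$$\ell_K(\gamma)\geq\int_c h(B\dot c,\dot c).\tag{2}$$

**Proof:** (1) Each $d_n$ is bounded by the Euclidean distance, so it suffices to prove pointwise convergence. Let $z(t)$ be a Lipschitz curve in $\mathbb R^2$. For almost every $t$, we have $(u_{K_n}\circ z)'=\zeta\cdot\dot z$ for every subgradient $\zeta$ of $u_{K_n}$ at $z(t)$, and likewise for $u_K$. Limits of subgradients are subgradients, so the lengths of $z$ converge, by dominated convergence. Hence $\limsup d_n\leq d_K$.

Let $P_n:[0,1]\to\partial K_n$ be the geodesic from $p$ to $q$. Its acceleration is future timelike, so $-\langle P_n,w\rangle$ is convex for every future causal vector $w$. The $P_n$ thus lie in uniformly bounded caps. A subsequence converges on $]0,1[$, with derivatives converging almost everywhere. The limit $P$ is a rectifiable curve in $\partial K$ of length $\lim d_n(p,q)$. By convexity, $p-P(0^+)$ is future causal or zero. Since $u_K$ is $1$-Lipschitz, the segment joining these two points lies in $\partial K$ and has length zero. The same holds at $q$, so that $d_K\leq\liminf d_n$.

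(2) By Theorem 3.1(1) and a diagonal argument, we need only consider regular $K_n\to K$. By (1), $\limsup\ell_{K_n}(\gamma)\leq\ell_K(\gamma)$. The opposite inequality will follow once we know that the axes of $\gamma$ in $\partial K_n$ meet a fixed bounded set.

Take affine coordinates $(a_+,a_-,a_0)$, varying continuously with $(\rho,\tau)$, in which the metric is $da_0^2-da_+da_-$, the functions $a_\pm$ increase towards the future, and $\gamma$ multiplies $a_\pm$ by $e^{\pm l}$, where $l:=\ell_h(\gamma)$. Let $P(s)$ be the unit speed axis, and let $L$ be its period. Along $P$, the functions $a_\pm$ are strictly convex, and $a_\pm(s+L)=e^{\pm l}a_\pm(s)$. It follows that $a_\pm>0$ and $\pm\dot a_\pm\geq(1-e^{-l})a_\pm/L$. Hence
$$1\geq-\dot a_+\dot a_-\geq(1-e^{-l})^2a_+a_-/L^2.$$
The point of the axis at which $a_+=a_-$ therefore lies in a bounded cap.

(3) In the same coordinates, $c(t)=(e^t,e^{-t},0)$. Reparametrise $P$ by the increasing function $t$ given by $e^{2t}=-\dot a_+/\dot a_-$. Then $\langle\dot c,dP\rangle=(-\dot a_+\dot a_-)^{1/2}ds\leq ds$. The vector $Q:=P-X\circ c$ satisfies $Q(t+l)=\rho(\gamma)Q(t)$ and $\langle c,Q\rangle\leq0$. Since $\ddot c=c$,
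$$\ell_K(\gamma)-\int_ch(B\dot c,\dot c)\geq\int_0^l\langle\dot c,dQ\rangle=-\int_0^l\langle c,Q\rangle\,dt\geq0.\quad\square$$

By (1), $Y_K$ is a complete CAT(0) space, and geodesic segments of $\partial K_n$ converge to those of $Y_K$. Let $\Sigma_K$ be the open subset of $\partial K$ at which all support planes are spacelike. We use the same symbol for its image in $Y_K$.

**Lemma 3.4**

*Let $(K_n)$ be an exhaustion of $K$.*

*(1) There exist equivariant $1$-Lipschitz maps $R_n:\partial K_n\to Y_K$ such that $R_n(p_n)\to p$ whenever $p_n\to p$.*

*(2) $Y_K$ has no proper, non-empty, closed, convex, invariant subset.*

*(3) For all $a,b,c\in Y_K$, we have $[a,b]\setminus\overline\Sigma_K\subseteq[a,c]\cup[b,c]$.*

**Proof:** (1) We use the normal flow, as in [2] and [3]. For $j>n$, the function $f:=H_j-H_n$ is invariant and non-negative. Let $X_t$ and $B_t$ correspond to $H_n+tf$, and let $x_t$ be the flow of $-B_t^{-1}\nabla f$. Then $\partial_t(X_t(x_t))=-fx_t$. For a vector $e_t$ carried by this flow,
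$$\partial_t\|B_te_t\|^2=-2f\,h(B_te_t,e_t)\leq0.$$
We obtain an equivariant $1$-Lipschitz map $\partial K_n\to\partial K_j$ which moves each point into its causal past. That past meets $K$ in a compact set, and we define $R_n$ to be the limit of these maps along an ultrafilter. If $p_n\to p$, then every accumulation point of $R_n(p_n)$ in $\partial K$ lies in the causal past of $p$, and hence at distance zero from $p$.

(2) Let $\phi$ be the distance to a non-empty, closed, convex, invariant subset. It is convex and invariant. Choose $q\in\partial K$ with $\phi(q)<\epsilon$, and points $q_n\to q$. Straighten a fixed one-vertex triangulation of $S$ at $q_n$. By degree, every point of $\partial K_n$ has a translate in one of finitely many geodesic triangles $(q_n,\gamma q_n,\gamma'q_n)$, with $\gamma$ and $\gamma'$ independent of $n$. Given $p_n\to p$, let $p_n^*$ be such translates. They subconverge to a point $p^*$, and $\phi(p^*)<\epsilon$ by convexity. Since $\phi(R_np_n)=\phi(R_np_n^*)$, we have $\phi(p)<\epsilon$. Thus $\phi$ vanishes.

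(3) Suppose that some $p\in[a,b]$ lies at positive distance from $\Sigma_K\cup[a,c]\cup[b,c]$. After a perturbation, we may suppose that $a,b,c\in\partial K$. The corresponding triangles of $\partial K_n$ are uniformly bounded. For large $n$, they contain half-disks of a fixed radius $r$ which miss $\Sigma_K$, and these have area at least $\pi r^2/2$. This is absurd, since the area density $(1-\|\nabla u_{K_n}\|^2)^{1/2}$ tends to zero almost everywhere outside $\Sigma_K$. $\square$

## 4 - Length spectra.

This section is devoted to the following result, in which the two affine deformations may differ.

**Proposition 4.1**

*If $\ell_K=\ell_{K'}$, then $Y_K$ and $Y_{K'}$ are equivariantly isometric.*

We first recall the theory of geodesic currents (c.f. [5] and [21]). Let $\mathcal G$ be the set of ordered pairs of distinct points of $\partial\Gamma$. It parametrises the oriented geodesics of the universal cover of every negatively curved metric $g$ on $S$. A *current* is a Radon measure on $\mathcal G$ invariant under $\Gamma$ and under reversal.

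The geodesics crossing a given one from right to left have coordinates $(t,\theta)$, namely the position and angle of the crossing. In these coordinates, the Liouville current of $g$ is $\mu_g=\frac12\sin\theta\,d\theta\,dt$. In particular, $d(p,q)$ is the measure of the set of geodesics having $p$ on their left and $q$ on their right.

Let $\mathcal P$ be the set of pairs $(\alpha,\beta)$ such that $\beta$ crosses $\alpha$ from right to left. The group $\Gamma$ acts properly on $\mathcal P$, and the intersection number $i(\mu,\nu)$ is the mass of $\mu\times\nu$ on $\mathcal P/\Gamma$. It is continuous, and $i(\mu_g,\gamma)=\ell_g(\gamma)$, where the two orientations of $\gamma$ each carry weight $1/2$. Multiples of closed geodesics are dense among currents, and the space of projective currents is compact. Finally, if $\ell_{g_n}\to\ell$, then $\mu_{g_n}$ converges weakly to a current which depends only on $\ell$.

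By the *curvature* of a region we mean the absolute value of its total curvature. If $(\alpha,\beta)$, $(\beta,\eta)$ and $(\alpha,\eta)$ lie in $\mathcal P$, then, by the Gauss-Bonnet theorem,
$$\theta(\alpha,\eta)-\theta(\alpha,\beta)-\theta(\beta,\eta)=\kappa\geq0,\tag{3}$$
where $\kappa$ is the curvature of the triangle that these geodesics bound.

The first lemma shows that almost flat strips are rare (c.f. [11] for flat strips of a fixed smooth metric). Given a unit vector $v$ at $p$, let $\mathcal B_\delta(v)$ be the set of geodesics whose backward and forward ends are seen from $p$ at angles less than $\delta$ from $-v$ and $v$ respectively. Let $W_\delta(v)$ be the supremum of their distances to $p$.

**Lemma 4.2**

*For all $R,\epsilon>0$, there exists $\delta>0$ with the following property. If every closed ball of radius $R$ in $(\tilde S,g)$ has curvature at least $1$, then, at every point $p$,*

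*(1) $\int W_\delta(v)\,dv\leq\epsilon$; and*

*(2) the geodesics subtending an angle of at least $\pi-\delta$ at $p$ have $\mu_g$-measure at most $4\epsilon$.*

**Proof:** Consider a sequence of such pointed surfaces, and let $\delta_k\to0$. Pull the curvature measures back to $\mathbb R^2$ by the exponential maps. Since these maps expand distances, every closed disk of radius $R$ has mass at least $1$. Extract a subsequence along which the mass of every rational open disk converges in $[0,\infty]$. Let $E$ be the complement of the union of those disks for which the limit is zero. Then $E$ meets every closed disk of radius $R$.

Let $W(v)\in[0,2R]$ be the greatest width of an open strip which misses $E$ and has $\mathbb Rv$ as one of its sides. We claim that $W=0$ almost everywhere. Fix $v$ and $r>0$. For large $T$, there is a point of $E$ within $R$ of $Tv$. The directions whose left-hand strip of width $r$ contains this point include an arc of length comparable to $r/T$, at distance $O(1/T)$ from $v$. The set of directions whose left-hand strip of width $r$ misses $E$ thus has no density point. The same holds on the right, and the claim follows.

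Suppose now that $v_k\to v$, and that $\eta_k\in\mathcal B_{\delta_k}(v_k)$ lies at distance at least $r$ from the base point. The triangle spanned by this point and $\eta_k$ has curvature at most $2\delta_k$. Let $n_k$ be the direction of the nearest point of $\eta_k$. The sector of the triangle lies in $\{w\cdot n_k>0\}$, and subconverges to a half-plane bounded by $\mathbb Rv$. By convexity, $d(\exp w,\eta_k)\geq r-w\cdot n_k$, so the triangle contains every point of the sector for which $w\cdot n_k<r$. Hence $W(v)\geq r$. The functions $W_{\delta_k}$ are therefore eventually uniformly bounded and tend to zero almost everywhere. This proves (1).

By $(3)$, each element of $\mathcal B_\delta(v)$ crosses the geodesic through $p$ normal to $v$ at an angle within $\delta$ of $\pi/2$. It thus does so within $W_\delta(v)/\cos\delta$ of $p$. For small $\delta$, this gives $\mu_g(\mathcal B_\delta(v))\leq4\delta W_\delta(v)$. Each geodesic as in (2) lies in $\mathcal B_\delta(v)$ for an arc of directions $v$ of length at least $\delta$, and (2) follows upon integrating. $\square$

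Now let $(K_n)$ and $(K'_n)$ be exhaustions of $K$ and $K'$, with induced metrics $g_n$ and $g_n'$. The maps $X_n$ are uniformly bounded on a fundamental domain, so these metrics have bounded diameter, and Lemma 4.2 applies to them with a fixed $R$. Their Liouville currents $\mu_n$ and $\mu_n'$ have the same limit $\mu$. Consequently, for any Borel sets $Q_n$ contained in a fixed compact subset of $\mathcal G$, there exist $r_n\to0$ such that
$$\mu_n(Q_n)\leq\mu_n'(N_{r_n}(Q_n))+r_n,\tag{4}$$
where $N_r$ denotes the $r$-neighbourhood.

**In Lemmas 4.3 to 4.7, we suppose that $i(\mu,\mu)>0$.** The areas of $g_n$ and $g'_n$, being proportional to the self-intersections of their currents, then have a positive limit.

For $z=(\alpha,\beta)\in\mathcal P$, let $P_n(z)$ and $\theta_n(z)$ be the point and the angle at which $\alpha$ and $\beta$ cross for $g_n$. Define $P_n'$ and $\theta_n'$ likewise. Let $z^{t,\psi}=(\alpha,\beta^{t,\psi})$, where $\beta^{t,\psi}$ crosses $\alpha$, for $g_n$, at angle $\psi$ and at signed distance $t$ from $P_n(z)$.

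Let $\mathbb P_n$ be the normalisation of $\mu_n\times\mu_n$ on $\mathcal P/\Gamma$. Under $\mathbb P_n$, the unit tangent $v$ of $\alpha$ at $P_n(z)$ has the Liouville distribution, and $\theta_n$ is independent of $v$, with density $\frac12\sin\theta$. By continuity of $i$, the measures $\mathbb P_n$ and their analogues $\mathbb P_n'$ converge weakly to the same *probability* measure. They are thus tight. Furthermore, we may couple random elements $z$ and $\hat z$, with laws $\mathbb P_n$ and $\mathbb P'_n$, so that their distance tends to zero in probability. Here we have fixed a complete invariant metric on $\mathcal P$. We write $z_n\sim w_n$ when the distance from $z_n$ to $w_n$ tends to zero, and we call a sequence *bounded* when it is relatively compact.

Given a sequence of probability spaces, call a property of sequences of outcomes *generic* if, for every $\epsilon>0$, there are events $G_n$ of probability at least $1-\epsilon$ such that every sequence eventually lying in $G_n$ has this property. The following rules are consequences of Markov's inequality and Fubini's theorem.

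* A countable conjunction of generic properties is generic.
* Random variables tend to zero generically if and only if they do so in probability. They are generically bounded if they are bounded in $L^1$.
* Generic properties pull back under maps whose image measures have uniformly integrable densities.
* If a property of $(z_n,y_n)$ is generic for product measures, then, for generic $(z_n)$, it holds for generic $(y_n)$.

A *generic sequence* is one having the countably many generic properties in use. Every statement about $z$ has a counterpart for $\hat z$, with the roles of $g_n$ and $g_n'$ exchanged.

**Lemma 4.3**

*Let $(z_n)$ be generic, and translate it by elements of $\Gamma$ so that the Gauss images $x_n$ of $p_n:=P_n(z_n)$ are bounded.*

*(1) The maps sending a point of $\partial\Gamma$ to its direction as seen from $p_n$ are equicontinuous. In particular, $(z_n)$ is bounded.*

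*(2) If $\psi_n-\theta_n(z_n)\to0$, then $z_n^{0,\psi_n}\sim z_n$.*

*(3) If $\delta_n\to0$, then $W_{\delta_n}$ tends to zero at the directions of both geodesics of $z_n$.*

*(4) If $w_n\sim z_n$, then $\theta_n(w_n)-\theta_n(z_n)\to0$ and $d_n(P_n(w_n),P_n(z_n))\to0$. The same holds for $\theta_n'$, $P_n'$ and $d_n'$.*

**Proof:** The tangent plane of $\partial K_n$ at $p_n$ is $T_{x_n}\mathbb H^2$, and we identify $\partial\Gamma=\partial\mathbb H^2$ with its unit circle. The map $e$ sending a direction to the end of the corresponding $g_n$-ray is then a homeomorphism of this circle. If $P(s)$ is a ray with normal $N(s)$, then
$$\langle N(s),\dot P(0)\rangle=-\langle N(s),\dot P(s)-\dot P(0)\rangle\geq0.$$
Thus $e$ moves each point by at most $\pi/2$.

Suppose that $e$ sends an arc $I$ of small length $\epsilon$ to within $\delta<\epsilon/8$ of a point $\xi$. Each $v$ in the middle half of $I$ is then within $\pi/2-\epsilon/8$ of $\xi$, so that $e(-v)$ is at least $\epsilon/8$ away from $\xi$. Consider two geodesics through $p_n$ with such directions. The corresponding hyperbolic geodesics cross at an angle which tends to zero with $\delta$. These pairs form a proportion of all pairs at $p_n$ which depends only on $\epsilon$. By tightness, the probability that such an arc exists tends to zero with $\delta$, uniformly in $n$. Since $\theta_n$ generically stays away from $0$ and $\pi$, this proves (1).

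The mean length of the image under $e$ of an arc of length $\delta$ is $\delta$, and (2) follows. Assertion (3) follows from Lemma 4.2.

Suppose that $w_n\sim z_n$. By (1), the geodesics of $w_n$ lie in sets $\mathcal B_{\delta_n}$ about the directions of those of $z_n$, where $\delta_n\to0$. By formula $(3)$, the two crossing angles differ by at most $2\delta_n$. By assertion (3), both geodesics of $w_n$ pass within $o(1)$ of $p_n$. As their angle stays away from $0$ and $\pi$, they cross within $o(1)$ of $p_n$. The same argument applies to $g_n'$ at $\hat z_n$. Since $w_n\sim z_n\sim\hat z_n$, this proves (4). $\square$

By (1) and properness of the action, a generic sequence $(z_n)$ is bounded if and only if the Gauss images of the points $P_n(z_n)$ are bounded. These points themselves are then bounded too. Note also that the Gauss image of a random $g_n$-geodesic segment of length $t$ has mean length at most $t\,m(K_n)/\mathrm{Area}(g_n)$. Thus, if $(z_n)$ is generic and bounded, then every generic sequence of the form $z_n^{t_n,\psi_n}$, with $(t_n)$ bounded, is bounded.

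**Lemma 4.4**

*Generically, $\theta_n'(z_n)-\theta_n(z_n)\to0$.*

**Proof:** We follow Otal. Let $D(\theta)$ be the mean of $\theta_n'-\theta_n$, conditioned on $\theta_n=\theta$. The Liouville measure is invariant under rotations. Hence $D(\pi-\theta)=-D(\theta)$ and, by $(3)$, $D(\theta_1)+D(\theta_2)+D(\theta_3)\leq0$ whenever $\theta_1+\theta_2+\theta_3=\pi$. Integrating against $\sin\theta_1\sin\theta_2\sin\theta_3$ yields
$$0\geq\int_0^\pi D(\theta)\sin\theta\,\big((\pi-\theta)\cos\theta+\sin\theta\big)\,d\theta=\frac\pi2\int_0^\pi D(\theta)\sin\theta\cos\theta\,d\theta.$$
Consequently,
$$\mathbb E\big[\sin\theta_n+(\theta_n'-\theta_n)\cos\theta_n-\sin\theta_n'\big]\leq\mathbb E\big[\sin\theta_n-\sin\theta_n'\big].$$
By Lemma 4.3(4), $\theta_n'(z)-\theta_n'(\hat z)\to0$ in probability. Since $\theta_n'(\hat z)$ has the same law as $\theta_n(z)$, the right-hand side tends to zero. The result follows by strict concavity of the sine. $\square$

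Let $\sigma_n(t,\psi)$ be the signed $g_n'$-distance along $\alpha_n$ from $P_n'(z_n)$ to $P_n'(z_n^{t,\psi})$. For fixed $\psi$, the geodesics $\beta_n^{t,\psi}$ are disjoint, so $\sigma_n$ increases with $t$. We abbreviate $\theta_n(z_n)$ to $\theta_n$.

**Lemma 4.5**

*Generically, $\sigma_n(t,\theta_n)\to t$ for all $t$.*

**Proof:** By monotonicity and flow invariance, it suffices to treat a fixed $t>0$. Let $(z_n)$ be generic and bounded, and let $\epsilon>0$. Apply assertions (2) and (4) of Lemma 4.3 to $z_n$ and to $z_n^{t,\theta_n}$. Together with monotonicity, they yield $\delta>0$ such that, for large $n$,
$$-\epsilon\leq\sigma_n\leq\sigma_n(t,\theta_n)+\epsilon\quad\text{on}\quad[0,t]\times[\theta_n-\delta,\theta_n+\delta].$$
View this rectangle as a subset of $\mathcal G$. Its $\mu_n$-measure is $tc_n$, where $c_n:=\sin\theta_n\sin\delta$ is bounded below. Remove a proportion $\epsilon$ of it, so as to leave sets $Q_n$ such that $(\alpha_n,\eta_n)$ is generic for every choice of $\eta_n\in Q_n$. The sets $Q_n$ then eventually lie in a fixed compact set. By Lemmas 4.3(4) and 4.4, for any $r_n\to0$, the $g_n'$-coordinates of $N_{r_n}(Q_n)$ eventually lie in
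$$[-2\epsilon,\sigma_n(t,\theta_n)+2\epsilon]\times[\theta_n-\delta-o(1),\theta_n+\delta+o(1)].$$
By $(4)$, $(1-\epsilon)t\leq\liminf\sigma_n(t,\theta_n)+4\epsilon$. Hence $\liminf\sigma_n(t,\theta_n)\geq t$.

On the other hand, for a fixed angle, $\sigma_n(t,\theta_n)$ is a continuous additive cocycle over the geodesic flow of $g_n$. Its integral over the closed orbit $\gamma$ is $t\ell_{g_n'}(\gamma)$. By density of closed geodesics, its mean is $t\,i(\mu_n,\mu_n')/i(\mu_n,\mu_n)$, which tends to $t$. Since it is non-negative, it tends to $t$ in probability. $\square$

The next lemma shows that concurrent geodesics remain almost concurrent.

**Lemma 4.6**

*For generic $(z_n,\psi_n)$, where $\psi_n$ is uniform in $]0,\pi[$, we have $\sigma_n(0,\psi_n)\to0$.*

**Proof:** We may suppose that $(z_n)$ is bounded. Suppose that $s_n:=\sigma_n(0,\psi_n)\geq s>0$ along a subsequence, the negative case being symmetric. All the geometry below is that of $g_n'$.

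For rational $t$, let $\Delta_{n,t}$ be the triangle bounded by $\alpha_n$, $\beta_n^{t,\theta_n}$ and $\beta_n^{t,\psi_n}$. By Lemma 4.5, applied to $z_n$ and to $z_n^{0,\psi_n}$, its base runs from $t+o(1)$ to $t+s_n+o(1)$. By Lemma 4.4, applied to its three pairs of sides, and by $(3)$, its curvature tends to zero and its base angles stay away from $0$ and $\pi$. The side of $\alpha_n$ on which it lies depends only on the sign of $\psi_n-\theta_n$.

Let $(t,y)$ be Fermi coordinates on that side. A geodesic leaving $\alpha_n$ at angle $\theta$ reaches height $y$ within length $y/\sin\theta$, and its $t$-coordinate changes by no more than this. There is thus a fixed $r>0$ such that $\Delta_{n,t}$ eventually contains $[t+s/3,t+2s/3]\times[0,r]$. Hence, for every integer $T$, the curvature of $[-T,T]\times[0,r]$ tends to zero.

Let $\eta_n$ be the unit speed geodesic whose common perpendicular with $\alpha_n$ is $\{0\}\times[0,r/2]$. By the Gauss-Bonnet theorem, as long as $\eta_n$ stays in the above rectangle, $|\dot y|$ is bounded by the curvature of that rectangle. For large $n$, it therefore stays there for times in $[-T,T]$, and $\eta_n(\pm T)$ lies within $3r$ of $\alpha_n(\pm T)$.

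Write $\hat z_n=(\hat\alpha_n,\hat\beta_n)$. Apply Lemma 4.3(4) to $\hat z_n$ and to its images under the geodesic flow of $g_n'$ at times $\pm T$. We find that $\alpha_n$ and $\hat\alpha_n$ are $o(1)$-close at times $0$ and $\pm T$. The points $\eta_n(\pm T)$ are thus seen from $\hat\alpha_n(0)$ within an angle $O(r/T)$ of the directions of $\hat\alpha_n$. Since $\eta_n$ subtends an angle less than $\pi$, the same holds for its ends. As $T$ is arbitrary, Lemma 4.3(3) shows that the distance from $\hat\alpha_n(0)$ to $\eta_n$ tends to zero. This is absurd, since it tends to $r/2$. $\square$

**Lemma 4.7**

*If $(z_n,\hat z_n)$ and $(w_n,\hat w_n)$ are generic and bounded, then*
$$d_n(P_n(z_n),P_n(w_n))-d_n'(P_n'(\hat z_n),P_n'(\hat w_n))\to0.$$

**Proof:** Denote these four points by $p_n,q_n,p_n',q_n'$. Given $\epsilon$, take $\delta$ as in Lemma 4.2. By Lemma 4.6, we may choose a bounded number of $g_n$-geodesics through $p_n$, with $\delta/4$-dense directions, whose $g_n'$-representatives pass within $o(1)$ of $p_n'$. We do likewise at $q_n$.

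Let $Q_n$ be the set of geodesics which have $p_n$ on their left and $q_n$ on their right, and which subtend angles less than $\pi-\delta$ at both points. Then $\mu_n(Q_n)\geq d_n(p_n,q_n)-8\epsilon$. Each $\eta\in Q_n$ has on its left a chosen geodesic through $p_n$ whose ends, as seen from $p_n$, are at least $\delta/4$ away from those of $\eta$. It similarly has a chosen geodesic through $q_n$ on its right. By Lemma 4.3(1), the sets $Q_n$ lie in a fixed compact set, and all geodesics within a fixed distance of $Q_n$ separate two chosen geodesics in the same way.

For $g_n'$, any such geodesic either has $p_n'$ on its left and $q_n'$ on its right, or meets one of a bounded number of segments of length $o(1)$. By $(4)$,
$$d_n(p_n,q_n)-8\epsilon\leq d_n'(p_n',q_n')+o(1).$$
The result follows by symmetry. $\square$

**Proof of Proposition 4.1:** Let $U$ be a disk with closure in $\Sigma_K$. Over $U$, the slopes of $u_{K_n}$ are eventually uniformly less than $1$. Thus $U$ has bounded Gauss image, and its projection to $S$ has $g_n$-area bounded below.

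Suppose that $i(\mu,\mu)=0$. Then $\Sigma_K$ and $\Sigma_{K'}$ are empty and, by Lemma 3.4(3), $Y_K$ and $Y_{K'}$ are real trees. If $\mu=0$, then $\Gamma$ fixes a point of each, and we conclude by Lemma 3.4(2). Otherwise $\ell_K$ does not vanish on $[\Gamma,\Gamma]$, since the axes of this subgroup are dense in $\mathcal G$. Neither action then fixes an end. By Theorem 3.7 of [13], two such actions with the same length function have equivariantly isometric minimal subtrees. These subtrees are dense, by Lemma 3.4(2).

Suppose now that $i(\mu,\mu)>0$. For every rational disk $U$ as above, there is a bounded generic sequence with $P_n(z_n)\in U$, and likewise for $K'$. Take a non-empty, countable, $\Gamma$-invariant family of bounded generic sequences which includes these. Extract a subsequence along which all the points $P_n(z_n)$ and $P_n'(\hat z_n)$ converge. By Lemma 4.7, we obtain an equivariant isometry $\iota:E\to E'$ between non-empty, closed, invariant subsets containing $\Sigma_K$ and $\Sigma_{K'}$ respectively.

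Let $a,b\in E$ and $p\in[a,b]\setminus E$. The corresponding point $p'$ of $[\iota a,\iota b]$ is not in $E'$, for otherwise $\iota^{-1}p'$ would equal $p$. By Lemma 3.4(3), for all $c\in Y_K$,
$$d(p,c)=\max\big(d(a,c)-d(a,p),\ d(b,c)-d(b,p)\big),$$
and likewise for $p'$. Apply this first with $c\in E$, and then with $c$ on another segment having its ends in $E$. It follows that $p\mapsto p'$ extends $\iota$ to an equivariant isometry between the unions of all such segments. Taking closures and iterating, we extend $\iota$ to the closed convex hulls of $E$ and $E'$. By Lemma 3.4(2), these are $Y_K$ and $Y_{K'}$. $\square$

## 5 - Proof of result.

For a $2\times2$ matrix $M$, let $\|M\|_1$ be the sum of its singular values, and let $M^\#:=\mathrm{Tr}(M)\mathrm{Id}-M$ be its adjugate. Given metrics $g$ and $g'$ on $S$, define
$$F(g,g'):=\inf_w\int_S\|dw\|_1\,\mathrm{dArea}_g,$$
where $w:(S,g)\to(S,g')$ ranges over Lipschitz maps homotopic to the identity. This is a version of the functional of [8] and [28]. Given a Codazzi field $b$ of $h$, and a Codazzi field or measure $B$, define
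$$[b,B]:=\int_S\mathrm{Tr}(b^\#B)\,\mathrm{dArea}_h.$$
This pairing is symmetric. Since $b^\#$ is divergence-free,
$$[b,f\,\mathrm{Id}-\mathrm{Hess}_h(f)]=\int_Sf\,\mathrm{Tr}(b)\,\mathrm{dArea}_h,\tag{5}$$
and this remains true when one of $b$ and $f$ is a distribution. The following inequality is the key to uniqueness.

**Lemma 5.1**

*For all positive Codazzi fields $b$ and $B$ of $h$, we have $F(g_b,g_B)\geq[b,B]$.*

**Proof:** Let $g$ be a negatively curved metric. Let $M$ be a section of $\mathrm{End}(TS)$ which has positive symmetric part and satisfies $d^\nabla M=0$, both with respect to $g$. We first show that
$$F(g(M\cdot,M\cdot),g)\geq\int_S\mathrm{Tr}(M)\,\mathrm{dArea}_g.\tag{6}$$
Write a competitor as $w=\exp(V)$, for a Lipschitz vector field $V$. Let $J_s$ be the derivative of $\exp(sV)$, parallel transported back to the initial point. The integrand defining $F$ is then $\|J_1M^\#\|_1\mathrm{dArea}_g$. Take an orthonormal frame $(e_1,e_2)$ with $V$ a multiple of $e_1$, and set $j_i(s):=g(J_sM^\#e_i,e_i)$. By the Jacobi equation, $j_i''$ is a non-negative multiple of $j_i$, so that $|j_i|$ is convex. Since $j_i(0)>0$,
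$$\|J_1M^\#\|_1\geq\sum_i|j_i(1)|\geq\sum_i\big(j_i(0)+j_i'(0)\big)=\mathrm{Tr}(M)+\mathrm{Tr}(\nabla V\,M^\#).$$
The last term, multiplied by $\mathrm{dArea}_g$, is the exterior derivative of $\mathrm{dArea}_g(V,M\cdot)$, and $(6)$ follows. When $M$ is symmetric, the identity map shows that equality holds.

Now set $b_t:=(1-t)\mathrm{Id}+tb$ and $\phi(t):=F(g_{b_t},g_B)$. Fix $t_0\in[0,1]$. By Theorem 3.1(2), $g_{b_{t_0}}=g(A\cdot,A\cdot)$, where $g$ is isotopic to $g_B$ and $A$ is a positive Codazzi field of $g$. The map $Ab_{t_0}^{-1}$ intertwines the Levi-Civita connections of $h$ and $g$. Hence $M_t:=Ab_{t_0}^{-1}b_t$ satisfies $d^\nabla M_t=0$ for $g$, and $g_{b_t}=g(M_t\cdot,M_t\cdot)$. For $t$ near $t_0$, the symmetric part of $M_t$ is positive. By $(6)$, $\phi$ is bounded below near $t_0$ by an affine function which agrees with it at $t_0$. Being continuous, $\phi$ is therefore convex.

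At $t_0=0$, we may take $g=g_B$ and $A=B^{-1}$. The affine function is then $[b_t,B]$. By convexity, it bounds $\phi$ from below on the whole of $[0,1]$. $\square$

**Lemma 5.2**

*Let $K$ and $K'$ be future convex sets with $\ell_K=\ell_{K'}$, where $K$ lies over $h$ and has Codazzi measure $B$. Let $g_k'$ be the metrics of an exhaustion of $K'$. For every positive Codazzi field $b$ of $h$, and for every $k$,*
$$[b,B]\leq F(g_b,g_k').\tag{7}$$

**Proof:** Let $(K_n)$ be an exhaustion of $K$, and let $\epsilon>0$. It suffices to construct, for large $n$, equivariant $(1+2\epsilon)$-Lipschitz maps $\partial K_k'\to\partial K_n$. Indeed, Lemma 5.1 then gives
$$[b,B_n]\leq F(g_b,g_n)\leq(1+2\epsilon)F(g_b,g_k'),$$
and $[b,B_n]\to[b,B]$.

By Lemma 3.4(1) and Proposition 4.1, there is an equivariant $1$-Lipschitz map $\partial K_k'\to Y_K$. Approximate it uniformly, on a fundamental domain, by a Borel map taking finitely many values in $\partial K$. Move these values vertically to $\partial K_n$, and extend equivariantly. By Lemma 3.3(1), for any $\delta>0$ and all large $n$, we obtain in this way maps $w_n:\partial K'_k\to\partial K_n$ such that
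$$d_n(w_n(x),w_n(y))\leq d(x,y)+\delta\quad\text{whenever}\quad d(x,y)\leq1.$$

We remove the additive error by averaging. Let $\nu_x$ be the image under $\exp_x$ of a fixed smooth, radial probability density of small support. For $y$ near $x$, parallel transport shows that the $L^1$ transport distance from $\nu_x$ to $\nu_y$ is at most $(1+\epsilon)d(x,y)$. Their total variation distance is at most $Cd(x,y)$, where $C$ depends on neither $\delta$ nor $n$. An optimal transport plan may be chosen which leaves their common mass in place. The transport distance from $(w_n)_*\nu_x$ to $(w_n)_*\nu_y$ is thus at most $(1+\epsilon+C\delta)d(x,y)$. In a complete CAT(0) space, the barycentre is $1$-Lipschitz for this distance (Theorem 6.3 of [26]). For $\delta=\epsilon/C$, the barycentre of $(w_n)_*\nu_x$ therefore defines the desired map. $\square$

**Proof of Theorem 2.2:** The map is continuous by Lemma 3.3. Suppose that $K$ and $K'$ both lie over $h$ and have the same spectrum. Let $A$ be any Codazzi field of $h$, and set $b:=\mathrm{Id}+tA$, for small $t$. A matrix of non-negative determinant satisfies $\|M\|_1^2=\mathrm{Tr}(M)^2+(M_{12}-M_{21})^2$. Testing $F$ on the identity map thus yields
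$$F(g_b,g_k')\leq\int_S\|B_k'b^\#\|_1\,\mathrm{dArea}_h\leq[b,B_k']+Ct^2m(K_k'),$$
where $C$ depends only on $A$. By $(7)$ and by symmetry, $[\mathrm{Id}+tA,B-B']=O(t^2)$. Hence $[A,B-B']=0$ for every Codazzi field $A$.

Taking $A=f\,\mathrm{Id}-\mathrm{Hess}_h(f)$, we see from $(5)$ that $B-B'$ is trace-free. That is, $(\Delta-2)(H-H')=0$, and $B-B'$ is therefore smooth. We may now take $A=B-B'$, which gives $\int\mathrm{Tr}((B-B')^2)=0$. Thus $K'$ is a translate of $K$. By $(1)$, the same translation conjugates the affine deformations, and injectivity follows.

Suppose now that $(h_n,\ell_{K_n})$ converges. If $m(K_n)$ were unbounded, then, by Lemma 3.2, the rescaled sets $K_n/m(K_n)$ would subconverge, up to translation, to a set with $m=1$ and zero spectrum. This contradicts injectivity, since the light cone has $m=0$ and zero spectrum. Thus $m(K_n)$ is bounded, and $(K_n)$ subconverges in $\mathcal K_1[S]$. It follows that the image is closed and that the inverse is continuous. Finally, the image is dense by Theorem 3.1(2). $\square$

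**Proof of Theorem 2.1:** Given $(\rho,\tau,K_+,K_-)$, set $K_1:=K_+$ and $K_2:=-K_-$. These are future convex sets of $(\rho,\tau)$ and $(\rho,-\tau)$, and $\ell_{K_2}=\ell_{K_-}$. By $(1)$, the continuous function $f:=-(H_1+H_2)$ descends to $S$, and
$$B_1+B_2=f\,\mathrm{Id}-\mathrm{Hess}_h(f).$$
Thus $(2-\Delta)f$ is a non-negative measure. It vanishes only when $B_1=B_2=0$, which is the excluded case of the two light cones. Since the Green's function of $2-\Delta$ is positive, $f>0$. Applying $(2)$ to exhaustions of $K_1$ and $K_2$, and passing to the limit, we obtain
$$\ell_{K_1}+\ell_{K_2}\geq\min(f)\,\ell_h.$$
Hence $\Phi$ takes values in the set of filling pairs. It is continuous by Lemma 3.3.

Now let $K_1'$ and $K_2'$ be any future convex sets over some $h'$, with the same spectra as $K_1$ and $K_2$. By Theorem 3.1(2), there is a positive Codazzi field $b$ of $h$ such that $g_b$ is isotopic to $h'$. Comparing curvatures gives $\mathrm{Det}(b)=1$, so that $\mathrm{Tr}(b)\geq2$. For an exhaustion of $K_i'$, the identity map shows that $F(h',g_{i,k}')\leq m(K_{i,k}')$. By $(7)$ and $(5)$,
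$$m(K_1')+m(K_2')\geq[b,B_1+B_2]=\int_Sf\,\mathrm{Tr}(b)\,\mathrm{dArea}_h\geq2\int_Sf\,\mathrm{dArea}_h=m(K_1)+m(K_2).\tag{8}$$
Since $f>0$, equality forces $b=\mathrm{Id}$, that is, $h'=h$.

If two points of $\mathcal K_2[S]$ have the same image, then $(8)$ applies in both directions, and we may suppose that they have the same $\rho$. By Theorem 2.2, $K_i'=K_i+v_i$ for some vectors $v_i$. Comparing cocycles, we see that $v_1+v_2$ is fixed by $\rho$, and so vanishes. Thus $K'_\pm=K_\pm+v_1$, and $\Phi$ is injective.

Consider next a sequence in $\mathcal K_2[S]$, lying over $(h_n)$, whose images converge to a filling pair $(\ell_+,\ell_-)$. Fix $h_0\in\mathrm T[S]$. By Theorem 2.2, the convex sets over $h_0$ with the same spectra converge. By $(8)$, $m(K_{1,n})+m(K_{2,n})$ is therefore bounded.

Let $\mu_K$ denote the current determined by $\ell_K$. When $K$ is regular, $\ell_h(\gamma)$ is at most the integral of $\mathrm{Tr}(B^{-1})$ along the closed $g_B$-geodesic $\gamma$. By density of closed geodesics,
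$$i(\mu_K,\mu_h)\leq\pi\,m(K),$$
and this extends to all $K$ by continuity. If $(h_n)$ left every compact subset of $\mathrm T[S]$, then the currents $\mu_{h_n}$ would be unbounded (c.f. [5]). A projective limit of them would have zero intersection with the currents of both $\ell_+$ and $\ell_-$, which contradicts the filling condition.

We may thus suppose that $(\rho_n)$ converges. By Lemma 3.2, we may also suppose that $K_{1,n}$ and some translates $K_{2,n}+v_n$ converge, together with their cocycles. Then $v_n-\rho_n(\gamma)v_n$ converges for every $\gamma$, and so $(v_n)$ converges. The limiting pair has spectra $(\ell_+,\ell_-)$, and so is not a pair of light cones. The sequence therefore subconverges in $\mathcal K_2[S]$.

It follows that $\Phi^{-1}$ is continuous, and that the image of $\Phi$ is closed in the set of filling pairs. It is dense by Theorem 3.1(3), and so $\Phi$ is onto. $\square$

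**Proof of Corollary 2.3:** Mess [20] shows that the Mess domains over $h$ are parametrised, up to translation, by measured laminations. For the domain of $\lambda$, the spectra of the level surfaces of the cosmological time converge to $i(\lambda,\cdot)$ as the time tends to zero (c.f. [4]). By Lemma 3.3(2), this domain has spectrum $i(\lambda,\cdot)$. By Theorem 2.2, it is the only convex set over $h$ with this spectrum.

By Theorem 1.3 of [16], the universal cover of $(S,d)$ is equivariantly isometric to the boundary of some future convex set. Its spectrum $\ell_d$ thus lies in $\mathcal L[S]$. It dominates a multiple of $\ell_h$, by the Švarc-Milnor lemma, so Theorem 2.1 applies to $(\ell_d,i(\lambda,\cdot))$.

It remains to show that a set $K$ with spectrum $\ell_d$ is bounded by a Cauchy surface with metric $d$. By Proposition 4.1, $Y_K$ is the universal cover of $(S,d)$, so $\Gamma$ acts properly on it. Let $(K_n)$ be an exhaustion of $K$, and let $p_n\in\partial K_n$ be bounded. Write $p_n=\gamma_nq_n$, where the Gauss images of the $q_n$ are bounded. Both $R_n(p_n)$ and $R_n(q_n)$ are bounded, so $(\gamma_n)$ takes finitely many values. The slopes of $u_{K_n}$ are thus locally uniformly less than $1$, and $\partial K$ is spacelike. It is then cocompact and coincides with $Y_K$. Every boundary point of the Mess domain lies in a null support plane, so $\partial K$ lies in the interior of that domain, and projects to a Cauchy surface. $\square$

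**Proof of Corollary 2.4:** Fix $h$. By Theorem 2.2 and homogeneity, the space in question is homeomorphic to the set of translation classes of convex sets over $h$ with $m(K)=1$. This set is compact by Lemma 3.2. Pairing $B$ with a suitably scaled, countable, dense family of test fields identifies it with a compact, convex subset of Hilbert space. This subset is infinite-dimensional, since a multiple of $\mathrm{Id}+f\,\mathrm{Id}-\mathrm{Hess}_h(f)$ occurs for every $C^2$-small smooth function $f$. By Keller's theorem [18], every such subset is homeomorphic to the Hilbert cube. $\square$

## A - Bibliography.

[1] Bankovic A., Leininger C. J., Marked-length-spectral rigidity for flat metrics, *Trans. Amer. Math. Soc.*, **370**, (2018), 1867–1884

[2] Barbot T., Béguin F., Zeghib A., Prescribing Gauss curvature of surfaces in 3-dimensional spacetimes: application to the Minkowski problem in the Minkowski space, *Ann. Inst. Fourier*, **61**, (2011), 511–591

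[3] Belraouti M., Sur la géométrie de la singularité initiale des espaces-temps plats globalement hyperboliques, *Ann. Inst. Fourier*, **64**, (2014), 457–466

[4] Benedetti R., Guadagnini E., Cosmological time in (2+1)-gravity, *Nuclear Phys. B*, **613**, (2001), 330–352

[5] Bonahon F., The geometry of Teichmüller space via geodesic currents, *Invent. Math.*, **92**, (1988), 139–162

[6] Bonahon F., Kleinian groups which are almost Fuchsian, *J. Reine Angew. Math.*, **587**, (2005), 1–15

[7] Bonsante F., Fillastre F., The equivariant Minkowski problem in Minkowski space, *Ann. Inst. Fourier*, **67**, (2017), 1035–1113

[8] Bonsante F., Mondello G., Schlenker J. M., A cyclic extension of the earthquake flow II, *Ann. Sci. Éc. Norm. Supér.*, **48**, (2015), 811–859

[9] Bonsante F., Schlenker J. M., Fixed points of compositions of earthquakes, *Duke Math. J.*, **161**, (2012), 1011–1054

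[10] Constantine D., Marked length spectrum rigidity in nonpositive curvature with singularities, arXiv:1507.04970

[11] Coudène Y., Schapira B., Generic measures for geodesic flows on nonpositively curved manifolds, *J. Éc. polytech. Math.*, **1**, (2014), 387–408

[12] Croke C. B., Rigidity for surfaces of non-positive curvature, *Comment. Math. Helv.*, **65**, (1990), 150–169

[13] Culler M., Morgan J. W., Group actions on $\mathbb R$-trees, *Proc. London Math. Soc.*, **55**, (1987), 571–604

[14] Duchin M., Leininger C. J., Rafi K., Length spectra and degeneration of flat metrics, *Invent. Math.*, **182**, (2010), 231–277

[15] Fillastre F., Prosanov R., Polyhedral surfaces in flat (2+1)-spacetimes and balanced cellulations on hyperbolic surfaces, arXiv:2312.14266

[16] Fillastre F., Slutskiy D., Embeddings of non-positively curved compact surfaces in flat Lorentzian manifolds, arXiv:1703.07253

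[17] Fillastre F., Smith G., A note on invariant constant curvature immersions in Minkowski space, arXiv:1808.05201

[18] Keller O. H., Die Homoiomorphie der kompakten konvexen Mengen im Hilbertschen Raum, *Math. Ann.*, **105**, (1931), 748–758

[19] Labourie F., Métriques prescrites sur le bord des variétés hyperboliques de dimension 3, *J. Diff. Geom.*, **35**, (1992), 609–626

[20] Mess G., Lorentz spacetimes of constant curvature, *Geom. Dedicata*, **126**, (2007), 3–45

[21] Otal J. P., Le spectre marqué des longueurs des surfaces à courbure négative, *Ann. of Math.*, **131**, (1990), 151–162

[22] Prosanov R., Schlenker J. M., Smith G., On (2,1)-dimensional anti-de Sitter spacetimes with convex boundary, arXiv:2610.05506

[23] Rockafellar R. T., Wets R. J. B., *Variational analysis*, Springer-Verlag, Berlin, (1998)

[24] Schlenker J. M., Hyperbolic manifolds with convex boundary, *Invent. Math.*, **163**, (2006), 109–169

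[25] Smith G., On the Weyl problem in Minkowski space, arXiv:2005.01137

[26] Sturm K. T., Probability measures on metric spaces of nonpositive curvature, *Contemp. Math.*, **338**, (2003), 357–390

[27] Tamburelli A., Prescribing metrics on the boundary of anti-de Sitter 3-manifolds, *Int. Math. Res. Not. IMRN*, (2018), no. 5, 1281–1313

[28] Trapani S., Valli G., One-harmonic maps on Riemann surfaces, *Comm. Anal. Geom.*, **3**, (1995), 645–681
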